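\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{corr}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\bx}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}

\title{On asymptotically optimal confidence intervals for logistic models with arbitrary design and nearly linear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct confidence intervals and tests for linear contrasts in logistic regression with $n$ observations and $p$ coefficients, without sparsity. The design is deterministic and enters only through its largest leverage $h$. If the linear predictor is bounded and $h\log^2 n\to0$, a polynomial-time estimator is asymptotically normal and attains the information bound for every contrast. For balanced designs this allows $p=o(n/\log^2n)$, whereas maximum likelihood in general needs $p=o(\sqrt n)$. A logarithmic factor is unavoidable: there are orthogonal designs with $p\asymp n/\log n$ for which a single coefficient has no $\sqrt n$-consistent estimator. The method is a randomized form of the one-step correction behind the desparsified lasso. It maps Gaussian laws centered at the unknown parameter exactly to such laws, and its iterates yield a $p$-dimensional Gaussian pivot. The positive results extend to Poisson regression.
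\end{abstract}

\section{Introduction}

For the linear model with $p<n$, the dimension is no obstacle to inference on a contrast. Least squares is unbiased, and Huber \cite{huber} showed that all its contrasts are asymptotically normal as soon as the largest diagonal entry $h$ of the hat matrix tends to zero. Nothing else about the design matters. For a balanced design, by which we mean $h=O(p/n)$, the condition is $p=o(n)$.

No comparable result has been available for logistic regression. The classical theory of maximum likelihood \cite{haberman,portnoy,heshao} requires $p=o(\sqrt n)$ or stronger conditions. Beyond this point the bias can exceed the standard error, as in the incidental parameter problem \cite{neyman}. The jackknife extends the range to about $p=n^{2/3}$ for regular random designs \cite{lin}. When $p$ is proportional to $n$, the bias can be described and removed if the covariates are Gaussian \cite{sur,zhao}, but that description depends on their distribution. This leaves a basic question. For a general design, how large may $p$ be if one coefficient is to be estimated efficiently, or even at rate $n^{-1/2}$, by any method? In particular, does Huber's condition suffice?

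We answer this question up to one logarithmic factor. For bounded linear predictors:
\begin{itemize}
\item If $h\log^2n\to0$, every contrast can be estimated efficiently, with uniformly valid Gaussian confidence intervals and in polynomial time. There is no further condition on the design (Theorem \ref{th2} and Corollary \ref{cor1}).
\item Huber's condition does not suffice. There are balanced designs with $h\asymp1/\log n$ for which the minimax error of one coefficient is at least $n^{-1/4}$ (Theorem \ref{th3}).
\end{itemize}
We do not determine the exact power of the logarithm, which lies between one and two.

Our starting point is the idea of van de Geer, B\"uhlmann, Ritov and Dezeure \cite{vdg} and Zhang and Zhang \cite{zz}: correct an initial estimator by an approximate inverse of the Gram matrix applied to the score, so as to obtain a Gaussian pivot. In those papers sparsity makes the remainder small. Here we replace the fitted values in the correction by simulated responses, chosen so that the correction has \emph{no} remainder when the initial estimator is itself Gaussian. We then show that repeating the correction drives an arbitrary starting value to this Gaussian law.

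\subsection{Related work}

The theory for generalized linear models in \cite{vdg} allows $p>n$. It assumes that the coefficient vector and the rows of the inverse information matrix are sparse, with at most $o(\sqrt n/\log p)$ nonzero coefficients. It does not address dense models with $\sqrt n\ll p\ll n$.

Corrections of higher order have a long history. They include projected scores \cite{waterman}, bias corrections for panels \cite{hahn,fernandez}, and estimating equations that are orthogonal to a prescribed order \cite{bonhomme}. Iterated bootstrap bias reduction \cite{kolt} reaches $p=n^{\alpha}$, $\alpha<1$, for sufficiently smooth functionals in models satisfying normal approximation conditions. Higher-order influence functions \cite{liu} reach nearly linear dimension for certain doubly robust functionals of i.i.d.\ data. These methods control the terms of a Taylor expansion through a block structure, through moment conditions on random covariates, or through smoothness in the Euclidean norm. A bound on the leverages alone gives no such control once $ph$ is large. To our knowledge, no earlier result covers arbitrary designs of nearly linear dimension. See \cite{maleki} for a recent discussion of functional estimation in high dimensions.

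Several of our ingredients are borrowed. The conditional probability in Lemma \ref{lem1} underlies the conditional score of Stefanski and Carroll \cite{stefanski} for measurement error models. Resampling given a sufficient statistic is the basis of co-sufficient sampling \cite{barber}. An auxiliary variable that comes into equilibrium with a system through conservative exchanges appears in Creutz's demon algorithm \cite{creutz}. Splitting a Gaussian vector by means of added noise is known as data fission \cite{leiner}, and conversions of Bernoulli into Gaussian variables occur in average-case reductions \cite{brennan}. Our coupling uses Moser's flow construction \cite{moser}, and our lower bound uses moment matching as in \cite{lepski}. The new elements are the Gaussian-preserving correction for a general design, its dimension-free contraction, and the resulting theory of inference.

\subsection{Organization of the paper}

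Section \ref{secmethod} describes the randomized correction, and Section \ref{secpivot} shows that it produces a Gaussian pivot. In Section \ref{seceff} we turn the pivot into an efficient estimator, discuss the assumptions and give the lower bound. Section \ref{secext} treats random designs, models with many fixed effects, and Poisson regression. All proofs are in Section \ref{secproofs}.

\section{Logistic models with fixed design}

Let $\Lambda(t):=e^t/(1+e^t)$. We observe independent binary responses $Y=(y_1,\ldots,y_n)^T$, $n\ge2$, with
\begin{equation}\label{model}
\PP[y_i=1]=\Lambda(\eta_i),\qquad \eta_i:=x_i^T\beta^0 .
\end{equation}
The deterministic $n\times p$ matrix $\bx$ has rows $x_i^T$. For a set $G$ of indices, $\bx_G$ and $Y_G$ consist of the corresponding rows. We make the following assumption, in which $B>0$ may depend on $n$.
\begin{itemize}
\item[(A1)] The matrix $\bx$ has rank $p$, and $\beta^0\in\mathcal B(B):=\{\beta:\|\bx\beta\|_\infty\le B\}$.
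\end{itemize}
Write
\[
\Omega:=(\bx^T\bx)^{-1},\qquad h:=\max_i x_i^T\Omega x_i ,
\]
so that $p/n\le h\le1$. Further, let $\eps_i:=y_i-\Lambda(\eta_i)$, $v_i:=\Lambda'(\eta_i)$ and $V:=\operatorname{diag}(v_i)$. The inverse Fisher information is $\Theta:=(\bx^TV\bx)^{-1}$, and the information bound for a contrast $a^T\beta^0$, $a\neq0$, is $\sigma_a^2:=a^T\Theta a$. The letter $C$ denotes universal constants, and $\preceq$ is the positive semidefinite order.

\subsection{The method: Randomizing the one-step correction}\label{secmethod}

Applied to an initial estimator $b$, the correction of \cite{vdg} reads
\begin{equation}\label{onestep}
b+\hat\Theta\,\bx^T\bigl(Y-\Lambda(\bx b)\bigr),
\end{equation}
with $\hat\Theta$ an approximation of $\Theta$. It removes the error of $b$ to first order. The second-order term has nonzero mean, which can be of order $\sqrt{ph}$ standard errors even when $b$ is as accurate as possible. We avoid further expansion by using an exact identity.

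\begin{lemm}\label{lem1}
Let $s>0$, and let $u\sim\N(\eta,s)$ and $y\sim\mathrm{Bernoulli}(\Lambda(\eta))$ be independent. Put $q:=\Lambda(u+s(y-1/2))$ and, given $(u,y)$, draw $y^*\sim\mathrm{Bernoulli}(q)$. Then
\[
\EE[y-q]=0\qquad\text{and}\qquad u+s(y-y^*)\sim\N(\eta,s).
\]
\end{lemm}

Note that $q$ is computed without knowledge of $\eta$. To obtain a multivariate version, take a set $G$ of observations and numbers $m,\tau>0$ with
\begin{equation}\label{small}
m\,\bx_G\Omega\bx_G^T\preceq I .
\end{equation}
One \emph{round} transforms $b\in\R^p$ as follows, with fresh random draws.
\begin{itemize}
\item[(R1)] Draw $\xi\sim\N(0,I-m\bx_G\Omega\bx_G^T)$, and put $u:=\bx_Gb+\xi$.
\item[(R2)] Given $(u,Y_G)$, draw independent $y_i^*\sim\mathrm{Bernoulli}(\Lambda(u_i+y_i-1/2))$, $i\in G$.
\item[(R3)] Draw $\zeta\sim\N(0,\tau\Omega)$, and return
\begin{equation}\label{round}
R_{G,m,\tau}(b):=b+m\Omega\,\bx_G^T(Y_G-Y_G^*)+\zeta .
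\end{equation}
\end{itemize}
This is (\ref{onestep}) with $m\Omega$ as the approximate inverse and with simulated responses as fitted values.

\begin{lemm}\label{lem2}
If $b\sim\N(\beta^0,m\Omega)$ is independent of $Y_G$, then $R_{G,m,\tau}(b)\sim\N(\beta^0,(m+\tau)\Omega)$.
\end{lemm}

Both lemmas are proved in Section \ref{proofinv}. The noise $\zeta$ is not needed to preserve normality. It is needed to approach it, because otherwise the iterates could remain on a lattice.

\subsubsection{Iterating the correction}

Put
\begin{equation}\label{defK}
K:=\lceil1600\,e^B\log n\rceil ,
\end{equation}
and let $M$ be a tuning parameter that satisfies
\begin{itemize}
\item[(A2)] $K\le M\le 1/(Kh)$.
\end{itemize}
A partition $G_0,G_1,\ldots,G_K$ of $\{1,\ldots,n\}$ is \emph{admissible} if
\begin{equation}\label{adm}
\frac1{2M}\,\bx^T\bx\preceq\bx_{G_k}^T\bx_{G_k}\preceq\frac2M\,\bx^T\bx,\qquad k=1,\ldots,K .
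\end{equation}
To find one, assign each index independently to each of $G_1,\ldots,G_K$ with probability $1/M$, and to $G_0$ with the remaining probability. By Lemma \ref{lem3} below, the result is admissible with probability at least $1/2$. We repeat until this happens and regard the partition as fixed from then on. The responses play no part in this step.

Let $\Pi$ be the projection onto the convex set $\mathcal B(B+1)$ in the norm $\|\bx\cdot\|_2$. With $\tau:=M/(4K)$ and $m_k:=M/4+k\tau$, define
\begin{equation}\label{chain}
b_0:=0,\qquad b_k:=R_{G_k,m_{k-1},\tau}(\Pi b_{k-1}),\quad k=1,\ldots,K .
\end{equation}
Condition (\ref{small}) holds in every round because $m_{k-1}\le M/2$. Finally, set
\begin{equation}\label{tilde}
\tilde\beta:=b_K+\zeta',\qquad \zeta'\sim\N(0,M\Omega/2).
\end{equation}
Each round requires one convex quadratic program and standard linear algebra. Since $K\le n$ under (A2), the procedure runs in polynomial time.

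\subsection{Theoretical result: A Gaussian pivot}\label{secpivot}

\begin{theo}\label{th1}
Consider model \textup{(\ref{model})} and assume \textup{(A1)} and \textup{(A2)}. For every admissible partition, the law of $\tilde\beta$ satisfies
\[
d_{\mathrm{TV}}\Bigl(\mathcal L(\tilde\beta),\ \N\bigl(\beta^0,M(\bx^T\bx)^{-1}\bigr)\Bigr)\le\frac1n .
\]
\end{theo}

A proof is given in Section \ref{proofth1}.

\begin{remark}
The approximation holds jointly for all $p$ coordinates, and the covariance matrix is known. Hence every exact procedure for the Gaussian linear model with known variance can be applied to $\tilde\beta$, and its error probability changes by at most $1/n$. This includes $\chi^2$ tests for groups of any size and simultaneous intervals that take dependence into account. For fixed $B$ and $M=K$, the theorem requires only that $h\log^2n$ be below a constant. The intervals are then longer than the efficient ones by a factor of order $\sqrt{\log n}$. We remove this factor next.
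\end{remark}

\subsection{Efficient estimation and optimality}\label{seceff}

We now spend a vanishing fraction of the data on $\tilde\beta$ and use the rest, $G_0$, for one last correction. We assume
\begin{itemize}
\item[(A3)] $\delta:=(e^{5B}K^2h)^{1/3}\le1/4$,
\end{itemize}
and take $M:=e^BK/\delta$. Then $MKh=e^{-4B}\delta^2$, so (A2) holds. Note that $\delta^3\le Ce^{7B}h\log^2n$.

Draw $\zeta''\sim\N(0,M\Omega)$ and put $b^\pm:=\tilde\beta\pm\zeta''$. We use $b^-$ to estimate the weights and $b^+$ as the initial estimator. Writing $[t]_B$ for the point of $[-B,B]$ closest to $t$, let
\[
\hat v_i:=\Lambda'\bigl([x_i^Tb^-]_B\bigr),\qquad
\hat\Theta:=\Bigl(\sum_{i\in G_0}\hat v_ix_ix_i^T\Bigr)^{-1},\qquad
s_i:=2Mx_i^T\Omega x_i .
\]
Our estimator is
\begin{equation}\label{bhat}
\hat b:=b^++\hat\Theta\sum_{i\in G_0}x_i\psi_i,\qquad
\psi_i:=y_i-\Lambda\bigl(x_i^Tb^++s_i(y_i-1/2)\bigr),
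\end{equation}
and the estimated variance of $a^T\hat b$ is $\hat\sigma_a^2:=a^T\hat\Theta a$. If $\tilde\beta$ were exactly Gaussian, $\hat b$ would be exactly unbiased by Lemma \ref{lem1}. We have the following main result.

\begin{theo}\label{th2}
Consider model \textup{(\ref{model})} and assume \textup{(A1)} and \textup{(A3)}. Then
\[
\hat b-\beta^0=\Theta\,\bx^T\eps+\Delta ,
\]
where, for all $a\ne0$ and $t>0$,
\[
\PP\bigl[|a^T\Delta|>t\sigma_a\bigr]\le\frac{C\delta}{t^2}+\frac1n .
\]
Furthermore,
\[
\PP\bigl[|\hat\sigma_a^2/\sigma_a^2-1|>t\bigr]\le\frac{C\sqrt\delta}{t}+\frac1n .
\]
\end{theo}

A proof is given in Section \ref{proofth2}. The leading term is the efficient linear term for the full sample. The partition and the auxiliary random draws affect only $\Delta$.

\subsubsection{Uniform convergence}

The constants in Theorem \ref{th2} do not depend on the design, the parameter or the contrast. Let $\Phi$ be the standard normal distribution function.

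\begin{corr}\label{cor1}
Assume that $\bx$ has rank $p$ and that \textup{(A3)} holds. Then
\[
\sup_{\beta^0\in\mathcal B(B)}\ \sup_{a\ne0}\ \sup_{z\in\R}\
\biggl|\PP_{\beta^0}\biggl[\frac{a^T(\hat b-\beta^0)}{\hat\sigma_a}\le z\biggr]-\Phi(z)\biggr|
\le C\bigl(e^{7B}h\log^2n\bigr)^{1/12}.
\]
\end{corr}

A proof is given in Section \ref{proofcor}. If $B$ is fixed and $h\log^2n\to0$, the intervals
\[
a^T\hat b\pm\Phi^{-1}(1-\alpha/2)\,\hat\sigma_a
\]
therefore have asymptotic coverage $1-\alpha$, uniformly over $\mathcal B(B)$ and over all contrasts.

\subsubsection{Discussion of the assumptions}\label{secass}

A bounded linear predictor is also assumed in Theorem 3.3 of \cite{vdg}. The bound need not be known. When $h\log^2n\to0$, one may run the method with
\begin{equation}\label{autoB}
B_n:=\frac1{14}\log\frac1{h\log^2n}.
\end{equation}
Then $B_n\to\infty$, and the right-hand side in Corollary \ref{cor1} still tends to zero.

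Both assumptions are invariant under linear reparametrization. In particular, there is no condition on the eigenvalues of $\bx^T\bx$. The two logarithms have different origins. We need about $\log n$ rounds to forget the starting value, and each round needs a batch whose own leverages are $O(1/\log n)$. The numerical constants were chosen to keep the proofs short, and we make no claim about performance at moderate sample sizes.

\subsubsection{Optimality and necessity of the logarithm}

The variance $\sigma_a^2$ cannot be improved. Let $\delta\to0$ and consider the submodel $\beta^0+t\Theta a/\sigma_a$, along which the contrast changes by $t\sigma_a$. The linear predictors change by at most $2|t|(e^Bh)^{1/2}\to0$. Since $|\Lambda''|\le\Lambda'$, a Taylor expansion shows that the log-likelihood ratio is $tW-t^2/2+o(1)$, where $W:=a^T\Theta\bx^T\eps/\sigma_a$ is asymptotically standard normal. By Theorem \ref{th2}, $a^T(\hat b-\beta^0)/\sigma_a=W+o_{\PP}(1)$. Thus $a^T\hat b$ is asymptotically efficient in the usual local sense whenever $\|\bx\beta^0\|_\infty$ stays away from $B$.

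The leverage condition is necessary up to a factor $\log n$. Consider the one-way layout with $p$ groups of size $T$. Here $n=pT$, and $x_i$ is the $j$th unit vector for all $i$ in group $j$. Hence $h=1/T=p/n$. The target is $\bar\beta:=p^{-1}\sum_j\beta_j$, whose information bound is at most $4e^B/n$.

\begin{theo}\label{th3}
Let $\kappa:=\tanh(B/2)$ and $\gamma:=(\kappa/6)^{T+2}$. In the one-way layout, every estimator $\hat\theta$, randomized or not, satisfies
\[
\sup_{\beta\in\mathcal B(B)}\PP_\beta\bigl[|\hat\theta-\bar\beta|\ge\gamma\bigr]\ge\frac12-\frac{B^2}{p\gamma^2}.
\]
In particular, if $B$ is fixed and $T+2\le\log n/(4\log(6/\kappa))$, then
\[
\inf_{\hat\theta}\sup_{\beta\in\mathcal B(B)}\PP_\beta\bigl[|\hat\theta-\bar\beta|\ge n^{-1/4}\bigr]\ge\frac12-o(1).
\]
\end{theo}

A proof is given in Section \ref{proofth3}. If $p$ is a power of two, multiplying $\bx$ by a Hadamard matrix whose first column consists of ones gives a design with entries $\pm1$ and Gram matrix $nI$. In that design $\bar\beta$ is the first coefficient. So $p=o(n)$ does not guarantee $\sqrt n$-consistency even for orthogonal designs.

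\section{Particular designs and count responses}\label{secext}

\subsection{Random design}

Let $x_i=\Sigma^{1/2}z_i$, with $\Sigma$ positive definite. Suppose that the $z_i$ are i.i.d.\ and isotropic, with $\EE\exp[(u^Tz_i)^2/L^2]\le2$ for all unit vectors $u$ and a fixed $L$. Their coordinates may be dependent and their law is unknown. For $p=o(n)$, standard sub-Gaussian bounds \cite[Chapters 4 and 6]{vershynin} give $h=O_{\PP}((p+\log n)/n)$. Corollary \ref{cor1} applies conditionally on $\bx$, with the choice (\ref{autoB}).

If $\|\bx\beta^0\|_\infty=O_{\PP}(1)$, we obtain efficient intervals for $p=o(n/\log^2n)$. If only $\|\Sigma^{1/2}\beta^0\|_2\le L$, which is the scaling of \cite{sur}, then $\|\bx\beta^0\|_\infty\le2L^2\sqrt{\log n}$ with probability tending to one. In that case it suffices that $p\le n\exp(-C_L\sqrt{\log n})$ for a constant $C_L$. This includes $p=n^\alpha$ for every $\alpha<1$.

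\subsection{Fixed effects and paired comparisons}

In an $N\times T$ logit panel with individual and time effects, the effects contribute less than $1/N+1/T$ to each leverage. Suppose that the linear predictor is bounded, and that the other covariates have leverages $o(1/\log^2(NT))$ after the effects are projected out. Then Corollary \ref{cor1} applies when $\min(N,T)/\log^2(NT)\to\infty$. The bias corrections of \cite{fernandez}, which cover more general link functions, are derived for $N\asymp T$.

In the Bradley--Terry model with one score fixed at zero, the leverage of a comparison is the effective resistance between its two players in the comparison multigraph. Assumption (A1) restricts only the score differences of players who meet. Hence all score differences can be estimated efficiently on any connected graph whose edges have effective resistance $o(1/\log^2n)$. For example, let the players lie on a line, and let each meet the $d$ nearest on either side once. Every edge lies in a clique of size $d+1$, so $h\le2/(d+1)$, and $d/\log^2n\to\infty$ suffices. Earlier distributional results include \cite{gao} for Erd\H os--R\'enyi graphs. Error bounds for maximum likelihood on general graphs are given in \cite{chen}.

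\subsection{Poisson regression}

Let $y_i\sim\mathrm{Poisson}(e^{\eta_i})$ be independent, with $v_i:=e^{\eta_i}$ and $\eps_i:=y_i-v_i$. Keep $B$ fixed and modify the method as follows. Take $K:=\lceil1600\exp(B+e^B)\log n\rceil$ and $M:=(K/h)^{1/3}$. In round $k$, use only the indices $i\in G_k$ with $y_i\le1$. In (\ref{bhat}), use
\[
\hat v_i:=\exp\bigl([x_i^Tb^-]_B\bigr),\qquad \psi_i:=y_i-\exp(x_i^Tb^+-s_i/2).
\]

\begin{theo}\label{th4}
Assume \textup{(A1)} with fixed $B$, and let $h\log^2n\to0$. For the modified method, the conclusion of Theorem \ref{th1} holds for all large $n$. Moreover, uniformly in $\beta^0\in\mathcal B(B)$ and $a\ne0$,
\[
a^T(\hat b-\beta^0)=a^T\Theta\bx^T\eps+o_{\PP}(\sigma_a),\qquad \hat\sigma_a/\sigma_a=1+o_{\PP}(1),
\]
and $a^T(\hat b-\beta^0)/\hat\sigma_a$ converges weakly to $\N(0,1)$.
\end{theo}

A proof is given in Section \ref{proofth4}.

\section{Proofs and materials needed}\label{secproofs}

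The procedures are equivariant under invertible linear changes of the parameter. Except in Section \ref{proofth3}, we may therefore assume
\[
\bx^T\bx=I,\qquad\text{so that}\qquad \|x_i\|_2^2\le h .
\]
Then $\Pi$ is a Euclidean projection. We use the elementary bounds $e^{-|t|}/4\le\Lambda'(t)\le1/4$ and $|\Lambda''|\le1$.

\subsection{Proof of Lemmas \ref{lem1} and \ref{lem2}}\label{proofinv}

In Lemma \ref{lem1}, put $t:=u+sy$. By Bayes' formula,
\[
\frac{\PP[y=1\mid t]}{\PP[y=0\mid t]}
=e^{\eta}\exp\biggl[\frac{(t-\eta)^2-(t-s-\eta)^2}{2s}\biggr]=e^{t-s/2}.
\]
Thus $q=\PP[y=1\mid t]$, which gives the first claim. It also shows that $(t,y^*)$ has the same law as $(t,y)$. Hence $t-sy^*$ has the law of $t-sy=u$.

In Lemma \ref{lem2}, we have $u\sim\N(\bx_G\beta^0,I)$ and $\operatorname{Cov}(b,u)=m\bx_G^T$. The vector $w:=b-m\bx_G^Tu$ is jointly Gaussian with $u$ and uncorrelated with it. So $w$ is independent of $(u,Y_G,Y_G^*)$. The triples $(u_i,y_i,y_i^*)$ are independent over $i$. By Lemma \ref{lem1} with $s=1$, the vector $u^*:=u+Y_G-Y_G^*$ has the same law as $u$. Therefore
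\[
b+m\bx_G^T(Y_G-Y_G^*)=w+m\bx_G^Tu^*
\]
has the same law as $w+m\bx_G^Tu=b$. Adding $\zeta$ completes the proof. \qed

\subsection{Existence of an admissible partition}

\begin{lemm}\label{lem3}
Under \textup{(A2)}, the random partition satisfies \textup{(\ref{adm})} with probability at least $1/2$.
\end{lemm}

\begin{proof}
We use the matrix Chernoff inequality \cite[Theorem 1.1]{tropp} in the following form. Let $S$ be a sum of independent positive semidefinite $p\times p$ matrices of norm at most $h$, with $\EE S=\mu I$. Then $(\mu/2)I\preceq S\preceq2\mu I$ with probability at least $1-2pe^{-\mu/(8h)}$.

For $S=\bx_{G_k}^T\bx_{G_k}$ we have $\mu/h=1/(Mh)\ge K$. A union bound shows that (\ref{adm}) fails with probability at most $2nKe^{-K/8}$. This is below $1/2$ because $K\ge1600\log n$.
\end{proof}

\subsection{Contraction of one round}

If two Bernoulli variables with close parameters are coupled, they occasionally differ by a whole unit, and such jumps prevent contraction. The next lemma shows that Gaussian noise of the size of a \emph{single} jump absorbs all the jumps at once.

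\begin{lemm}\label{lem4}
Let $a_1,\ldots,a_N\in\R^p$ satisfy $\|a_i\|_2^2\le\tau$, and let $\ell_i,d_i\in\R$. For $t\in[0,1]$, let $f_t$ be the density of $\sum_ia_iz_i+\zeta$, where $z_i\sim\mathrm{Bernoulli}(\Lambda(\ell_i+td_i))$ and $\zeta\sim\N(0,\tau I)$ are independent. There are random vectors $Z_0\sim f_0$ and $Z_1\sim f_1$, and random variables $\bar w_i\in[0,1]$, such that
\[
Z_1-Z_0=\sum_i\bar w_id_ia_i,\qquad \EE\bar w_i=\int_0^1\Lambda'(\ell_i+td_i)\,dt .
\]
\end{lemm}

\begin{proof}
Write $\pi_i=\Lambda(\ell_i+td_i)$. Let $f_{t,i}$ be the density obtained by omitting the $i$th summand, so that
\begin{equation}\label{mix}
f_t(z)=(1-\pi_i)f_{t,i}(z)+\pi_if_{t,i}(z-a_i).
\end{equation}
Define
\[
w_{t,i}(z):=\frac{\pi_i(1-\pi_i)}{f_t(z)}\int_0^1f_{t,i}(z-ra_i)\,dr,\qquad
U_t(z):=\sum_iw_{t,i}(z)\,d_ia_i .
\]
The density $f_t$ is multilinear in the $\pi_i$, and $\partial_t\pi_i=\pi_i(1-\pi_i)d_i$. Hence
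\begin{equation}\label{cont}
\partial_tf_t(z)=\sum_i\pi_i(1-\pi_i)d_i\bigl[f_{t,i}(z-a_i)-f_{t,i}(z)\bigr]=-\operatorname{div}(f_tU_t)(z).
\end{equation}

We next bound $w_{t,i}$. Let $\varphi$ be the $\N(0,\tau I)$ density. For $r\in[0,1]$,
\[
\varphi(z-ra_i)=e^{r(1-r)\|a_i\|_2^2/(2\tau)}\varphi(z)^{1-r}\varphi(z-a_i)^r
\le e^{1/8}\bigl[(1-r)\varphi(z)+r\varphi(z-a_i)\bigr].
\]
The inequality between the outer expressions is linear in $\varphi$. It therefore also holds for $f_{t,i}$, which is a mixture of translates of $\varphi$. Integrating over $r$ and using (\ref{mix}), we find
\[
0\le w_{t,i}(z)\le\frac{e^{1/8}}2\cdot\frac{\pi_i(1-\pi_i)\,[f_{t,i}(z)+f_{t,i}(z-a_i)]}{f_t(z)}\le1 .
\]

The field $U_t(z)$ is thus smooth and bounded, and $\dot z=U_t(z)$ defines a flow of diffeomorphisms $\Psi_t$, $0\le t\le1$. By (\ref{cont}) and Liouville's formula, $f_t(\Psi_t(z))\det D\Psi_t(z)$ does not depend on $t$. So if $Z_0\sim f_0$, then $Z_t:=\Psi_t(Z_0)\sim f_t$. Put $\bar w_i:=\int_0^1w_{t,i}(Z_t)\,dt$. The formula for $Z_1-Z_0$ is the integrated differential equation. The formula for $\EE\bar w_i$ follows from $\int w_{t,i}f_t=\pi_i(1-\pi_i)=\Lambda'(\ell_i+td_i)$.
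\end{proof}

\begin{lemm}\label{lem5}
Assume \textup{(\ref{small})} and $m^2h\le\tau$. For any $b,b'\in\mathcal B(B+1)$, the outputs $R(b)$ and $R(b')$ of the round $R=R_{G,m,\tau}$ can be coupled so that
\[
\EE\|R(b)-R(b')\|_2^2\le\|b-b'\|_2^2-\frac{me^{-B}}{50}\,\|\bx_G(b-b')\|_2^2 .
\]
\end{lemm}

\begin{proof}
Put $d:=b-b'$. Use the same $Y_G$ and $\xi$ in both rounds, and condition on them. Apply Lemma \ref{lem4} with
\[
a_i=mx_i,\qquad \ell_i=x_i^Tb'+\xi_i+y_i-1/2,\qquad d_i=x_i^Td .
\]
By the symmetry of $\zeta$, we may take $R(b)=b+m\bx_G^TY_G-Z_1$ and $R(b')=b'+m\bx_G^TY_G-Z_0$. Then
\[
R(b)-R(b')=(I-A)d,\qquad A:=m\sum_{i\in G}\bar w_ix_ix_i^T .
\]
By (\ref{small}), $0\preceq A\preceq I$. It follows that
\[
\|(I-A)d\|_2^2\le\|d\|_2^2-d^TAd=\|d\|_2^2-m\sum_{i\in G}\bar w_id_i^2 .
\]
The set $\mathcal B(B+1)$ is convex, so $|\ell_i+td_i|\le B+3/2+|\xi_i|$. Since $\Var(\xi_i)\le1$, Jensen's inequality gives $\EE e^{-|\xi_i|}\ge e^{-1}$. After removing the conditioning, we obtain $\EE\bar w_i\ge e^{-B-5/2}/4\ge e^{-B}/50$.
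\end{proof}

The coupling is defined for all $b,b'\in\R^p$ and depends measurably on them. Only the last estimate used that they lie in $\mathcal B(B+1)$.

\subsection{Proof of Theorem \ref{th1}}\label{proofth1}

We compare (\ref{chain}) with an ideal chain that has no projections:
\[
b_0^*\sim\N(\beta^0,m_0I),\qquad b_k^*:=R_{G_k,m_{k-1},\tau}(b_{k-1}^*),
\]
where $b_0^*$ is independent of the data. The batches are disjoint, so both chains are Markov. By Lemma \ref{lem2}, $b_k^*\sim\N(\beta^0,m_kI)$ for all $k$, and $m_K=M/2$.

By (A2), $m_{k-1}^2h\le M^2h/4\le\tau$. We may thus couple round $k$ of the two chains as in Lemma \ref{lem5}, with inputs $\Pi b_{k-1}$ and $b_{k-1}^*$. Let $\mathcal E_k$ be the event that $b_0^*,\ldots,b_{k-1}^*\in\mathcal B(B+1)$, with $\mathcal E_0$ the sure event. On $\mathcal E_k$ we have $\|\Pi b_{k-1}-b_{k-1}^*\|_2\le\|b_{k-1}-b_{k-1}^*\|_2$. Also $m_{k-1}\bx_{G_k}^T\bx_{G_k}\succeq I/8$ by (\ref{adm}). Hence
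\begin{equation}\label{rec}
\EE\bigl[\|b_k-b_k^*\|_2^2\,1_{\mathcal E_k}\bigr]
\le\Bigl(1-\frac{e^{-B}}{400}\Bigr)\,\EE\bigl[\|b_{k-1}-b_{k-1}^*\|_2^2\,1_{\mathcal E_{k-1}}\bigr].
\end{equation}
Since $B^2\le K\le M$, the initial value is
\[
\EE\|b_0^*\|_2^2=\|\bx\beta^0\|_2^2+pM/4\le nB^2+nM/4\le5nM/4 .
\]
With (\ref{defK}), this gives $\EE[\|b_K-b_K^*\|_2^2\,1_{\mathcal E_K}]\le(5M/4)\,n^{-3}$.

Each variable $x_i^T(b_k^*-\beta^0)$ is centered Gaussian with variance at most $Mh/2\le1/(2K)$. By (A1) and a union bound,
\[
\PP[\mathcal E_K^c]\le2nKe^{-K}\le2n^{-799}.
\]
The total variation distance between $\N(b,MI/2)$ and $\N(b',MI/2)$ is at most $\|b-b'\|_2/\sqrt{\pi M}$. As $b_K^*+\zeta'\sim\N(\beta^0,MI)$, the distance in the theorem is at most
\[
\PP[\mathcal E_K^c]+\frac{\EE[\|b_K-b_K^*\|_2\,1_{\mathcal E_K}]}{\sqrt{\pi M}}
\le2n^{-799}+\sqrt{\frac5{4\pi}}\;n^{-3/2}\le\frac1n .
\]
This proves the theorem. \qed

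\subsection{Proof of Theorem \ref{th2}}\label{proofth2}

The vector $\tilde\beta$ is independent of $(Y_{G_0},\zeta'')$. By Theorem \ref{th1}, on an enlarged probability space it agrees with probability at least $1-1/n$ with an exactly $\N(\beta^0,MI)$ vector that is also independent of $(Y_{G_0},\zeta'')$. We replace $\tilde\beta$ by this vector, which accounts for the terms $1/n$ in the theorem. Now $b^+$, $b^-$ and $Y_{G_0}$ are independent, and $b^\pm\sim\N(\beta^0,2MI)$. By Markov's inequality, it suffices to prove
\begin{equation}\label{goal}
\EE(a^T\Delta)^2\le C\delta\sigma_a^2,\qquad \EE|\hat\sigma_a^2-\sigma_a^2|\le C\sqrt\delta\,\sigma_a^2 .
\end{equation}
The choice of $M$ gives
\begin{equation}\label{ident}
e^BK/M=e^{3B}M^2h=\delta,\qquad\text{and hence}\qquad e^{2B}Mh\le\delta,\quad s_i\le2Mh\le1 .
\end{equation}

\medskip\noindent\emph{Step 1: The weights.}
Write $\bx_0:=\bx_{G_0}$. Let $V_0$ and $\hat V$ be the diagonal matrices with entries $v_i$ and $\hat v_i$, $i\in G_0$. All these entries lie in $[e^{-B}/4,1/4]$. By (\ref{adm}),
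\[
\sum_{i\notin G_0}v_ix_ix_i^T\preceq\frac K{2M}I\preceq2\delta\,\bx^TV\bx .
\]
So $\Theta_0:=(\bx_0^TV_0\bx_0)^{-1}$ exists, as does $\hat\Theta$, and
\begin{equation}\label{theta0}
\sigma_a^2\le a^T\Theta_0a\le(1+4\delta)\sigma_a^2 .
\end{equation}
Define
\[
r^0:=\bx_0\Theta_0a,\qquad r:=\bx_0\hat\Theta a,\qquad S:=\|(V_0-\hat V)r^0\|_2^2 .
\]
The vector $r^0$ is deterministic, whereas $r$ and $S$ are functions of $b^-$. Since $(r^0)^TV_0r^0=a^T\Theta_0a$, and since $|\hat v_i-v_i|\le|x_i^T(b^--\beta^0)|$, we have
\begin{equation}\label{r0}
\|r^0\|_2^2\le8e^B\sigma_a^2,\qquad \EE S\le2Mh\|r^0\|_2^2 .
\end{equation}
The identity $\hat\Theta-\Theta_0=\hat\Theta\bx_0^T(V_0-\hat V)\bx_0\Theta_0$ and the bound $\bx_0\hat\Theta\bx_0^T\preceq4e^BI$ yield $\|r-r^0\|_2^2\le16e^{2B}S$. Together with (\ref{ident}), this implies
\begin{equation}\label{rbounds}
\EE\|r\|_2^2\le C\|r^0\|_2^2,\qquad
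\|(V_0-\hat V)r\|_2^2\le2S+\tfrac18\|r-r^0\|_2^2\le Ce^{2B}S .
\end{equation}
The same identity gives $\hat\sigma_a^2-a^T\Theta_0a=r^T(V_0-\hat V)r^0$. By the Cauchy--Schwarz inequality,
\[
\EE|\hat\sigma_a^2-a^T\Theta_0a|\le(\EE\|r\|_2^2\;\EE S)^{1/2}\le Ce^B\sqrt{Mh}\;\sigma_a^2\le C\sqrt\delta\,\sigma_a^2 .
\]
In view of (\ref{theta0}), the second part of (\ref{goal}) follows.

\medskip\noindent\emph{Step 2: Decomposition.}
In the rest of the proof, sums run over $G_0$. Put $g_i:=x_i^T(b^+-\beta^0)\sim\N(0,s_i)$ and
\[
\rho_i:=\psi_i-\eps_i+\hat v_ig_i=\Lambda(\eta_i)-\Lambda\bigl(\eta_i+g_i+s_i(y_i-1/2)\bigr)+\hat v_ig_i .
\]
Since $a=\sum r_i\hat v_ix_i$, we have $a^T(\hat b-\beta^0)=\sum r_i(\hat v_ig_i+\psi_i)$. Therefore
\[
a^T\Delta=\underbrace{\sum r_i^0\eps_i-a^T\Theta\bx^T\eps}_{I}
+\underbrace{\sum(r_i-r_i^0)\eps_i}_{\mathit{II}}
+\underbrace{\sum r_i\rho_i}_{\mathit{III}} .
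\]
The two linear forms in $I$ have variances $a^T\Theta_0a$ and $\sigma_a^2$, and covariance $\sigma_a^2$. By (\ref{theta0}), $\EE I^2\le4\delta\sigma_a^2$. Since $b^-$ is independent of $Y_{G_0}$,
\[
\EE\mathit{II}^2\le\tfrac14\EE\|r-r^0\|_2^2\le Ce^{3B}Mh\,\sigma_a^2\le C\delta\sigma_a^2 .
\]

\medskip\noindent\emph{Step 3: The nonlinear term.}
Condition on $b^-$. Lemma \ref{lem1} gives $\EE\psi_i=0$; if $s_i=0$, this is trivial. Thus $\mathit{III}$ has conditional mean zero, and only its variance has to be bounded.

Given also $b^+$, the $\rho_i$ are independent, and each takes two values that differ by at most $s_i/4$. This part of the variance is at most $\sum r_i^2s_i^2/64$.

It remains to bound the variance of $F(b^+):=\EE[\mathit{III}\mid b^+,b^-]$. We have
\[
\nabla F=\sum r_ic_ix_i,\qquad
c_i:=\hat v_i-\EE\bigl[\Lambda'\bigl(\eta_i+g_i+s_i(y_i-1/2)\bigr)\bigm|b^+\bigr].
\]
Here $|c_i|\le|\hat v_i-v_i|+|g_i|+s_i/2$, so that
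\begin{equation}\label{cbound}
\EE[c_i^2\mid b^-]\le2(\hat v_i-v_i)^2+Cs_i .
\end{equation}
The Gaussian Poincar\'e inequality states that $\Var F(Z)\le2M\,\EE\|\nabla F(Z)\|_2^2$ for $Z\sim\N(\beta^0,2MI)$. Moreover $\|\nabla F\|_2^2\le\sum r_i^2c_i^2$, because $\bx_0^T\bx_0\preceq I$. Adding the two parts of the variance, we get
\[
\EE[\mathit{III}^2\mid b^-]\le CM\|(V_0-\hat V)r\|_2^2+CM^2h\|r\|_2^2 .
\]
By (\ref{r0}), (\ref{rbounds}) and (\ref{ident}), it follows that $\EE\mathit{III}^2\le Ce^{3B}M^2h\,\sigma_a^2=C\delta\sigma_a^2$. This proves the first part of (\ref{goal}). \qed

\subsection{Proof of Corollary \ref{cor1}}\label{proofcor}

The variable $W=\sum_{i=1}^n(a^T\Theta x_i)\eps_i/\sigma_a$ is a sum of independent centered terms and has variance one. By the Cauchy--Schwarz inequality,
\[
|a^T\Theta x_i|/\sigma_a\le(x_i^T\Theta x_i)^{1/2}\le2(e^Bh)^{1/2}.
\]
As $\EE|\eps_i|^3\le v_i$, the Berry--Esseen theorem gives $\sup_z|\PP[W\le z]-\Phi(z)|\le C(e^Bh)^{1/2}\le C\delta$.

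Apply Theorem \ref{th2} with $t=\delta^{1/4}$, and note that $1/n\le h\le\delta$. Outside an event of probability at most $C\delta^{1/4}$, both $|a^T\Delta|/\sigma_a$ and $|\hat\sigma_a/\sigma_a-1|$ are at most $\delta^{1/4}<3/4$. For $c\in[1/4,7/4]$ and $c'\in\R$ we have
\[
\sup_z|\Phi(cz+c')-\Phi(z)|\le C(|c-1|+|c'|).
\]
The Kolmogorov distance in the corollary is therefore at most $C\delta^{1/4}$. Finally, $\delta^3\le Ce^{7B}h\log^2n$. \qed

\subsection{Proof of Theorem \ref{th3}}\label{proofth3}

Let $k$ be the odd number in $\{T+1,T+2\}$. The points
\[
\pi_l:=\frac{1-\kappa}2+\frac{l\kappa}k,\qquad l=0,\ldots,k,
\]
lie in $[\Lambda(-B),\Lambda(B)]$. Let $\nu_0$ and $\nu_1$ be the probability measures that put mass $2^{1-k}\binom kl$ on $\pi_l$ for even and for odd $l$, respectively. By the mean value theorem for finite differences, every smooth $f$ satisfies
\[
\int f\,d\nu_1-\int f\,d\nu_0=2^{1-k}(\kappa/k)^kf^{(k)}(x)\qquad\text{for some }x\in[\pi_0,\pi_k].
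\]
This vanishes for polynomials of degree at most $T$. For $f=\Lambda^{-1}$, since $k$ is odd,
\[
f^{(k)}(x)=(k-1)!\,\bigl[x^{-k}+(1-x)^{-k}\bigr]\ge(k-1)!\,2^{k+1}.
\]
Put $\mu_j:=\int\Lambda^{-1}d\nu_j$. Using $k!\ge(k/e)^k$ and $k\le2^k$, we obtain
\[
\mu_1-\mu_0\ge\frac4k\Bigl(\frac\kappa e\Bigr)^k\ge4\Bigl(\frac\kappa6\Bigr)^k\ge4\gamma .
\]

Under prior $j\in\{0,1\}$, draw $\Lambda(\beta_1),\ldots,\Lambda(\beta_p)$ independently from $\nu_j$. Both priors are supported on $\mathcal B(B)$. The probability of any outcome in one group is a polynomial of degree $T$ in the success probability. Hence $Y$, and with it $\hat\theta$, has the same marginal law under both priors.

The events $\{|\hat\theta-\mu_j|<2\gamma\}$, $j=0,1$, are disjoint. So for some $j$ we have $|\hat\theta-\mu_j|\ge2\gamma$ with probability at least $1/2$. Under prior $j$, Chebyshev's inequality gives $\PP[|\bar\beta-\mu_j|>\gamma]\le B^2/(p\gamma^2)$. This proves the first claim. Under the condition of the second claim, $\gamma\ge n^{-1/4}$ and $B^2/(p\gamma^2)\le B^2Tn^{-1/2}\to0$. \qed

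\subsection{Proof of Theorem \ref{th4}}\label{proofth4}

Put $\delta:=(K^2h)^{1/3}$, which tends to zero. Then $K/M=M^2h=\delta$ and $MKh=\delta^2$, so (A2) holds for large $n$.

Let $J_k:=\{i\in G_k:y_i\le1\}$. Given $J_k$, the responses $y_i$, $i\in J_k$, are independent and binary with odds $e^{\eta_i}$. They thus follow model (\ref{model}). Condition (\ref{small}) passes from $G_k$ to its subset $J_k$, and $J_k$ is independent of the previous rounds. Lemmas \ref{lem2} and \ref{lem5} therefore apply conditionally on $J_k$. For $i\in G_k$ we have $\PP[i\in J_k]\ge\exp(-e^B)$. Averaging over $J_k$ gives (\ref{rec}) with $\exp(-B-e^B)$ in place of $e^{-B}$. The new value of $K$ compensates for this change, and the rest of Section \ref{proofth1} is unaltered.

In Section \ref{proofth2}, the weights $v_i$ and $\hat v_i$ now lie in $[e^{-B},e^B]$, and $|\hat v_i-v_i|\le e^B|x_i^T(b^--\beta^0)|$. For large $n$, Step 1 and the bounds for $I$ and $\mathit{II}$ hold with constants depending on $B$. In Step 3,
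\[
\rho_i=v_i\bigl(1-e^{g_i-s_i/2}\bigr)+\hat v_ig_i
\]
has mean zero given $b^-$ and does not depend on $y_i$. The gradient coefficients are $c_i=\hat v_i-v_ie^{g_i-s_i/2}$, and
\[
\EE[c_i^2\mid b^-]=(\hat v_i-v_i)^2+v_i^2(e^{s_i}-1).
\]
This gives (\ref{cbound}), and hence (\ref{goal}), with constants depending on $B$. Finally, $\EE|\eps_i|^3/v_i$ is bounded by a constant depending on $B$, so the argument of Section \ref{proofcor} gives the normal limit. \qed

\end{document}
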